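\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{The Makeenko--Migdal equation does not determine\\ the master field in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on $\Z^d$, with $d$ large, the Makeenko--Migdal equation does not identify the large-$N$ limit of Yang--Mills theory, even when it is supplemented by all the lattice symmetries, by positivity, and by reflection positivity. For the Wilson action, we prove that the planar strong-coupling series converges for couplings up to order $d^{-1/4}$, the scale predicted by Drouffe, Parisi, and Sourlas. Up to order $d^{-1/2}$, its sum is a positive and reflection positive solution. The gauge theory, however, departs from this solution at a coupling of order $d^{-1}$. In the intermediate range the equation has at least two symmetric positive solutions, and the positivity bootstrap cannot converge to the Wilson loop expectations.
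\end{abstract}

\section{Introduction}

Yang--Mills theory with structure group $U(N)$ is expected to become deterministic as $N\to\infty$. The limit is called the \emph{master field}. Y. Makeenko and A. Migdal \cite{MM} found a closed equation for its Wilson loops, in the hope that the theory could be solved by solving that equation. In two dimensions this program has succeeded. T. L\'evy \cite{Levy} proved the equation on the plane and showed that, with a condition at the unbounded face, it characterizes the master field. B. Driver, B. Hall, and T. Kemp \cite{DHK} gave local proofs of the equation, which has since been used to identify the master field on closed orientable surfaces. (See \cite{DN,Dahl} and the references there.) In this paper we ask whether the equation determines the master field in higher dimensions.

We work on the lattice. Each oriented edge $e$ of the torus $(\Z/L\Z)^d$, $L\geq3$, carries a variable $U_e\in U(N)$, with $U_{e^{-1}}=U_e^{-1}$. For a path $\gamma=e_1\cdots e_\ell$ we write $|\gamma|=\ell$ and $U_\gamma=U_{e_1}\cdots U_{e_\ell}$. With $\tr$ denoting the normalized trace, the Yang--Mills measure is
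\begin{equation}\label{measure}
d\mu=Z^{-1}e^{S(U)}\,dU,\qquad S(U)=2N^2\beta\sum_p\mathrm{Re}\,\tr(U_p).
\end{equation}
Here $dU$ is Haar measure and the sum is over unoriented plaquettes.

A \emph{loop function} is a function $w$ on closed paths in $\Z^d$ that equals $1$ on paths of length zero and is unchanged by cyclic shifts and by insertion of a backtrack $ee^{-1}$. A \emph{staple} of an edge $e$ is a path $\sigma$ such that $e\sigma^{-1}$ goes once around a plaquette. The large-$N$ \emph{Makeenko--Migdal equation} says that for each oriented edge $e$ and each loop $\gamma$ based at the initial vertex of $e$,
\begin{equation}\label{MM}
\sum_{\gamma=\gamma_1e\gamma_2}w(\gamma_1)w(e\gamma_2)-\sum_{\gamma=\gamma_1e^{-1}\gamma_2}w(\gamma_1e^{-1})w(\gamma_2)
=\beta\sum_\sigma\big(w(\sigma e^{-1}\gamma)-w(e\sigma^{-1}\gamma)\big),
\end{equation}
where $\sigma$ runs over the $2(d-1)$ staples of $e$.

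There are three natural side conditions. We call $w$ \emph{symmetric} if it is invariant under all automorphisms of $\Z^d$ and under reversal of loops. We call it \emph{positive} if the matrix $w(\gamma_i\gamma_j^{-1})$ is positive semidefinite for any loops $\gamma_i$ with a common base point. For the third condition \cite{OS,KZ}, let $\theta$ be the reflection in one of the hyperplanes
\begin{equation}\label{planes}
x_1=0,\qquad x_1=\tfrac12,\qquad x_1=x_2 .
\end{equation}
Consider paths $\alpha_i$ in one of the two closed half-spaces, with a common initial point and a common final point, both on the hyperplane. (For $x_1=\frac12$ these points are midpoints of edges.) A symmetric $w$ is \emph{reflection positive} if $w(\alpha_i(\theta\alpha_j)^{-1})$ is always positive semidefinite, for all three hyperplanes.

These conditions are the basis of the \emph{bootstrap} of P. Anderson and M. Kruczenski \cite{AK}, as developed by V. Kazakov and Z. Zheng \cite{KZ}. One imposes (\ref{MM}) and the side conditions on loops of bounded length and obtains upper and lower bounds on the plaquette value $w(p)$. The hope is that the bounds close in on the master field as the length increases.

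Equation (\ref{MM}) has exactly one solution in formal power series,
\begin{equation}\label{series}
w_\beta(\gamma)=\sum_{n\geq0}w_n(\gamma)\beta^n,
\end{equation}
which we call the \emph{strong-coupling series}. S. Chatterjee \cite{Chatt} represented it as a sum over string trajectories and proved that, for small $\beta$, it converges to the master field of $SO(N)$. The unitary groups are treated by J. Jafarov \cite{Jaf} and by J. Borga, S. Cao, and J. Shogren-Knaak \cite{BCS}. See also \cite{SZZ}, and \cite{Lem} for the heat kernel action. For the Wilson action, all the results of this kind that we know of require $\beta=O(1/d)$.

Our main result says that the series can converge, and satisfy every side condition, without being the master field.

\begin{theorem}[Failure of uniqueness]\label{main.thm}
Suppose $d\geq10^9$ and
\[
\frac3d\leq\beta\leq\frac{10^{-4}}{\sqrt d}.
\]
\begin{enumerate}
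\item The series (\ref{series}) converges for every loop. Its sum is a symmetric, positive, reflection positive solution of (\ref{MM}), with $w_\beta(p)\leq0.05$.
\item For all sufficiently large $N$ and all $L\geq3$, the Yang--Mills measure has $\E\{\tr(U_p)\}\geq0.3$.
\item Equation (\ref{MM}) has a second symmetric positive solution $w$, with $w(p)\geq0.3$.
\end{enumerate}
\end{theorem}

In particular, $w_\beta$ is feasible for the bootstrap at every level of truncation. The bootstrap lower bound on the plaquette therefore never exceeds $0.05$, while every large-$N$ limit of the true value is at least $0.3$.

Point 1 comes from the next two theorems, which hold in every dimension $d\geq2$. Let $\mathrm{area}(\gamma)$ be the least number of oriented plaquettes whose boundaries add up to $\gamma$ as a $1$-chain.

\begin{theorem}[Convergence]\label{radius.thm}
Let $\beta_d=10^{-3}(2d)^{-1/4}$. For every loop $\gamma$ of positive length,
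\[
\sum_{n\geq0}|w_n(\gamma)|\,\beta_d^{\,n}\leq4^{|\gamma|-1}.
\]
For $|\beta|\leq\beta_d$, the sum $w_\beta$ is a symmetric solution of (\ref{MM}) and obeys the area law
\begin{equation}\label{arealaw}
|w_\beta(\gamma)|\leq4^{|\gamma|-1}\left(|\beta|/\beta_d\right)^{\mathrm{area}(\gamma)}.
\end{equation}
\end{theorem}

\begin{theorem}[Positivity]\label{positive.thm}
If $\beta\geq0$ and $6\beta\sqrt{2d}+\sqrt\beta\leq10^{-3}$, then $w_\beta$ is positive and reflection positive.
\end{theorem}

The physical picture behind these results is an old one. Mean-field theory predicts a first-order transition at $\beta$ of order $1/d$; see \cite{DZ}. J.-M. Drouffe, G. Parisi, and N. Sourlas \cite{DPS} argued, by resumming the leading terms at large $d$, that the strong-coupling phase survives as a metastable phase up to order $d^{-1/4}$. Theorem \ref{radius.thm} proves convergence of the full planar series on their scale. Theorem \ref{positive.thm} shows that at $N=\infty$ the metastable phase is a true state. Extra solutions of Schwinger--Dyson equations are familiar for a single matrix in a potential with several wells \cite{BS2}. Here they occur for the standard Wilson action, with no symmetry broken.

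We prove Theorem \ref{radius.thm} in Section \ref{series.sec} by treating the dimension as a variable. The coefficient $w_n(\gamma)$ is a polynomial in $d$ whose coefficients grow at most exponentially in $n$, so it suffices to bound its degree. We do this by moving the gauge theory to the Cayley graph of a right-angled Artin group, where the necessary cancellations become a statement of independence. In Section \ref{positive.sec} we obtain $w_\beta$ as the long-time limit of a free diffusion, which gives Theorem \ref{positive.thm}. Section \ref{gauge.sec} makes the comparison with the gauge theory.

The constants are far from optimal, but the method does need $d$ to be large, and it leaves uniqueness open for $d=3$ and $d=4$. We also do not prove that the series diverges beyond the scale $d^{-1/4}$, or that the solution in Point 3 is reflection positive.

\section{Convergence of the strong-coupling series}\label{series.sec}

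\subsection{The set-up}

We will need the series on graphs other than $\Z^d$. Consider a locally finite graph in which some of the $4$-cycles are designated as plaquettes. Each plaquette has its own coupling, chosen from a finite list of variables. In (\ref{MM}) we then move $\beta$ inside the sum and replace it by the coupling $\beta_\sigma$ of the plaquette $e\sigma^{-1}$. For $\gamma=e\delta$ the equation becomes
\begin{equation}\label{root}
w(e\delta)=\cS w(e\delta)+\cD w(e\delta),
\end{equation}
with \emph{splitting} and \emph{deformation} terms
\begin{align}
\cS w(e\delta)&=\sum_{\delta=\delta_1e^{-1}\delta_2}w(\delta_1)w(\delta_2)-\sum_{\delta=\delta_1e\delta_2}w(e\delta_1)w(e\delta_2),\label{split}\\
\cD w(e\delta)&=\sum_\sigma\beta_\sigma\big(w(\sigma\delta)-w(e\sigma^{-1}e\delta)\big).\label{deform}
\end{align}
We call the initial edge $e$ the \emph{root}. Splitting shortens loops, and each deformation carries a coupling. Thus (\ref{root}) determines the coefficients of a formal solution, by induction first on the degree and then on the length.

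For existence we use a theorem of B. Collins, A. Guionnet, and E. Maurel-Segala \cite{CGM}. On a finite graph, for real couplings near zero, $\tr(U_\gamma)$ converges as $N\to\infty$ to a deterministic limit, which is analytic in the couplings and solves (\ref{MM}). By (\ref{root}), a given Taylor coefficient of this limit depends only on a bounded neighborhood of $\gamma$. Hence an infinite graph also has a unique formal solution, and each coefficient can be computed on any sufficiently large finite subgraph. By uniqueness, the solution is invariant under automorphisms that preserve the couplings. It is invariant under reversal of loops because (\ref{measure}) is invariant under complex conjugation.

Now let $\Gamma$ be a simple graph on the set of directions $\{1,\dots,D\}$. The \emph{right-angled Artin group} $A_\Gamma$ has one generator for each direction, and two generators are required to commute when they are adjacent in $\Gamma$. The plaquettes of its Cayley graph are the $4$-cycles given by these relations. We give those associated with the edge $\{i,j\}$ of $\Gamma$ the coupling $\beta_{ij}$, and we put $\beta_{ij}=0$ for nonadjacent pairs. If $\Gamma$ is complete, the Cayley graph is $\Z^D$.

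A \emph{letter} is a generator or its inverse, and $\beta_{ab}$ denotes the coupling between the directions of the letters $a$ and $b$. A word in the letters defines a path starting at the identity. We extend the formal solution to all words by setting it equal to zero on those that are not closed. The following is a formal version of the Eguchi--Kawai reduction \cite{EK}.

\begin{lemma}\label{word.lem}
For every letter $a$ and every word $\delta$,
\begin{align}
w(a\delta)={}&\sum_{\delta=\delta_1a^{-1}\delta_2}w(\delta_1)w(\delta_2)-\sum_{\delta=\delta_1a\delta_2}w(a\delta_1)w(a\delta_2)\nonumber\\
&+\sum_{b\neq a^{\pm1}}\beta_{ab}\big(w(bab^{-1}\delta)-w(aba^{-1}b^{-1}a\delta)\big).\label{word}
\end{align}
Consequently, the formal solution for $A_\Gamma$ is obtained from the one for $\Z^D$ by setting $\beta_{ij}=0$ for the nonadjacent pairs.
\end{lemma}

\begin{proof}
Suppose $a\delta$ is closed. A later occurrence of $a^{\pm1}$ traverses the root edge exactly when the two pieces of the corresponding splitting are closed. The other occurrences contribute zero, so (\ref{word}) is (\ref{root}). If $a\delta$ is not closed, then the deformed words with nonzero coupling are not closed, and each splitting has a piece that is not closed. Both sides then vanish. Finally, (\ref{word}) determines $w$ and involves $\Gamma$ only through the couplings.
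\end{proof}

When all the couplings equal $\beta$, we may let $b$ run over all $2D$ letters in (\ref{word}). Indeed, for $b=a^{\pm1}$ both deformed words reduce to $a\delta$, and the two terms cancel.

\subsection{A simple counting lemma}

If we iterate the recursion until only loops of length zero remain, without ever erasing backtracks, each term that we obtain is described by a finite tree. At a node carrying a loop of length $\ell\geq1$, we select a root and do one of the following.
\begin{enumerate}
\item Choose a second position and split into lengths $j$ and $\ell-2-j$, where $0\leq j\leq\ell-2$.
\item Choose a second position and split into lengths $j$ and $\ell-j$, where $1\leq j\leq\ell-1$.
\item Choose a \emph{type} of staple $\sigma$, of length $1$, $2$, or $3$, and replace the root $e$ by $\sigma$ or by $e\sigma^{-1}e$.
\end{enumerate}
A \emph{scheme} is the record of these choices.

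In this section the root is always the first position, and there is just one type, namely $bab^{-1}$ with $b$ left unspecified. In Section \ref{positive.sec} we will average over a set of roots and allow several types. The set of roots and the list of types may then depend on the choices already made along the branch. If each type has a nonnegative weight, the \emph{weight} of a scheme is the product of the weights of its staples and of its averaging coefficients.

\begin{lemma}\label{count.lem}
Suppose that at every root the weights of the available types add up to at most $10^{-3}$. Then the schemes starting from a loop of length $\ell\geq1$ have total weight at most $4^{\ell-1}$.
\end{lemma}

\begin{proof}
Put $A_m(0)=1$ for all $m$. For $\ell\geq1$, put $A_0(\ell)=0$ and
\[
A_{m+1}(\ell)=\sum_{j=0}^{\ell-2}A_m(j)A_m(\ell-2-j)+\sum_{j=1}^{\ell-1}A_m(j)A_m(\ell-j)+10^{-3}\sum_{j=0}^4A_m(\ell+j).
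\]
The two replacements in the third move give distinct lengths between $\ell$ and $\ell+4$. So, by induction, $A_m(\ell)$ bounds the total weight of the schemes of height at most $m$. The numbers $h_m=\sum_{\ell\geq1}4^{-\ell}A_m(\ell)$ satisfy $h_0=0$ and
\[
h_{m+1}\leq\tfrac1{16}(1+h_m)^2+h_m^2+0.341\,h_m .
\]
At $h_m=1/4$ the right-hand side is less than $0.246$. Hence $h_m\leq1/4$ for all $m$.
\end{proof}

Each use of the staple $bab^{-1}$ in a scheme introduces an unknown letter $b$, which we call a \emph{label}. Each splitting imposes an equation, saying that two letters are equal or are inverse to each other. These equations sort the labels into classes. A class is \emph{free} if it is not tied to any letter whose value is specified, such as a letter of the initial loop. If the equations are consistent and there are $k$ free classes, then there are exactly $(2D)^k$ solutions in dimension $D$.

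\subsection{The dimension as a variable}

Counting in this way will give the scale $d^{-1/2}$ (Lemma \ref{half.lem}). To reach $d^{-1/4}$ we need cancellations between schemes, and these are supplied by the next result.

\begin{proposition}\label{degree.prop}
Let $\gamma$ be a loop in $\Z^d$, regarded as a loop in $\Z^D$ for some $D\geq d$. Suppose that a monomial $\prod\beta_{ij}^{n_{ij}}$ of degree $n$ has a nonzero coefficient in $w(\gamma)$ and involves $k$ of the directions $d+1,\dots,D$. Then $n\geq4k$.
\end{proposition}

We first show how the proposition gives the convergence of the series.

\begin{proof}[Proof of Theorem \ref{radius.thm}]
Fix $\gamma$ and $n$, and let $w_n^D(\gamma)$ be the coefficient of $\beta^n$ in dimension $D\geq d$, with all couplings equal. Expand it by (\ref{word}), letting $b$ run over all letters. A scheme with $n$ deformations contributes $0$ or $\pm(2D)^k$, and neither the alternative, the sign, nor $k$ depends on $D$. Thus
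\[
w_n^D(\gamma)=\sum_kc_{n,k}(2D)^k\qquad(D\geq d),
\]
where $\sum_k|c_{n,k}|$ is at most the number $M_n$ of schemes with $n$ deformations.

Next we compute the same number from the series with separate couplings. By (\ref{word}), the coefficient of a monomial does not depend on $D$ and is unchanged by permutations of the directions $d+1,\dots,D$. By Proposition \ref{degree.prop}, then, $w_n^D(\gamma)$ is a fixed linear combination of the binomial coefficients $\binom{D-d}{k}$ with $k\leq n/4$. It follows that $c_{n,k}=0$ for $k>n/4$. Taking $D=d$ gives
\[
|w_n(\gamma)|\leq M_n(2d)^{n/4}.
\]
Lemma \ref{count.lem} says that $\sum_nM_n10^{-3n}\leq4^{|\gamma|-1}$, which is the first claim.

By absolute convergence, $w_\beta$ inherits (\ref{MM}) and the symmetries from the formal solution. The area of a loop is at most the sum of the areas of the two pieces of a splitting, and a deformation changes the area by at most one. So (\ref{root}) shows inductively that $w_n(\gamma)=0$ for $n<\mathrm{area}(\gamma)$, and (\ref{arealaw}) follows.
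\end{proof}

\subsection{Proof of the degree bound}

In the plane, the plaquette variables are independent. The next lemma extends this fact to a graph assembled from pieces that overlap in only one direction.

\begin{lemma}\label{sheet.lem}
Let $\mathcal W$ be a family of sets of vertices of $\Gamma$. Suppose that distinct members have at most one vertex in common, and that every clique of $\Gamma$ with at least two vertices lies in a member. Let $\gamma$ be a closed word in $A_\Gamma$ whose directions belong to a member $W_0$. Then $w(\gamma)$ depends only on the couplings $\beta_{ij}$ with $i,j\in W_0$.
\end{lemma}

\begin{proof}
Fix $N$ and a large ball about the identity in the Cayley graph. For $W\in\mathcal W$, let $A_W$ be the subgroup generated by $W$. A \emph{sheet} consists of the vertices of the ball in a coset $xA_W$, together with the edges between them whose directions are in $W$. Each plaquette lies in exactly one sheet. By the \emph{state} of a sheet we mean the restriction of $U$ to that sheet, modulo gauge transformations of that sheet. We claim that under Haar measure the states of the sheets are independent.

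To see this, add the vertices of the ball one at a time, in order of word length, each with its edges to earlier vertices. The Cayley graph is bipartite, so the edges added with a vertex $x$ lead to shorter elements. They correspond to the possible last letters of a shortest word for $x$. Any two shortest words for $x$ differ by a sequence of interchanges of neighboring letters whose directions are adjacent in $\Gamma$ \cite{HM}. Hence the new edges have distinct directions, and these directions form a clique $Q$.

If $|Q|\geq2$, then $Q$ lies in one member $W$ and meets every other member in at most one point. Thus, whatever the size of $Q$, at most one sheet receives more than one new edge. Any other sheet through $x$ receives an isolated vertex or a pendant edge, and its new state is determined by its old state. In the exceptional sheet, the new edge variables are Haar distributed and independent of all the earlier ones. By the invariance of Haar measure, the conditional law of its new state, given all the earlier variables, depends only on its old state. Independence is therefore preserved at each step, which proves the claim.

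The Yang--Mills density is a product of functions of the individual states, and $\tr(U_\gamma)$ is a function of the state of the sheet $A_{W_0}$. So the law of $\tr(U_\gamma)$ depends only on the couplings in that sheet. Letting $N\to\infty$ and taking Taylor coefficients gives the result.
\end{proof}

To choose $\mathcal W$ we borrow the minimization used by L. Lov\'asz and Y. Yemini \cite{LY} in their study of rigid frameworks in the plane.

\begin{proof}[Proof of Proposition \ref{degree.prop}]
Let $V_0=\{1,\dots,d\}$, and let $m$ be the number of pairs $\{i,j\}\not\subset V_0$ with $n_{ij}>0$. For such a pair, with $j\notin V_0$, multiply the variable of every edge in direction $j$ by $(-1)^{x_i}$. This preserves Haar measure and $U_\gamma$, and it changes the sign of exactly the plaquettes of type $\{i,j\}$. Thus $w(\gamma)$ is even in $\beta_{ij}$, and so $n\geq2m$. It remains to show that $m\geq2k$.

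Let the edges of $\Gamma$ be these $m$ pairs together with all the pairs in $V_0$. Consider families of vertex sets, each of size at least two, such that $V_0$ and each edge of $\Gamma$ are contained in members of the family. Define the cost of a family to be
\[
\sum_W(2|W|-3).
\]
Choose a family $\mathcal W$ of least cost and, subject to this, with the fewest members. Comparing with the family consisting of $V_0$ and the $m$ pairs, we see that its cost is at most $2d-3+m$.

Two members of $\mathcal W$ cannot share two vertices, since replacing them by their union would lower the cost. The edges of a triangle of $\Gamma$ cannot lie in three different members, since replacing those by their union would reduce the number of members without raising the cost. So every triangle lies in one member. Since each edge lies in only one member, every clique with at least two vertices lies in one member.

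Let $W_0$ be the member containing $V_0$. The word $\gamma$ is closed in $A_\Gamma$, and by Lemma \ref{word.lem} our monomial occurs in the formal solution for $A_\Gamma$. By Lemma \ref{sheet.lem}, all its directions lie in $W_0$. Hence $|W_0|\geq d+k$, and
\[
2(d+k)-3\leq2d-3+m.\qedhere
\]
\end{proof}

\section{Positivity using a free diffusion}\label{positive.sec}

Positivity is not preserved by analytic continuation. Nor can we deduce it from the measure (\ref{measure}), since in the range of interest $w_\beta$ is not the limit of that measure. Our strategy is to run the Langevin dynamics directly at $N=\infty$, starting from Haar distributed edge variables. Free diffusions were used in a similar way for convex potentials by A. Guionnet and D. Shlyakhtenko \cite{GS}. In place of convexity we use the counting of schemes.

\subsection{The diffusion}\label{diffusion.sec}

We use free stochastic calculus as in \cite{Bi,BS1}, and we refer to \cite{NS} for free independence. Consider a graph whose edges are either \emph{active} or \emph{frozen}. The frozen edges carry uniformly bounded operators, with $U_{e^{-1}}=U_e^*$, from a von Neumann algebra $\cB$ with trace $\tau$. Orient each active edge and give it a Haar unitary $B_e(0)$ and a free Brownian motion $Y_e$. All of these are free from one another and from $\cB$. Let $B_e$ be the unitary process with
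\[
dB_e=i\sqrt2\,dY_e\,B_e-B_e\,dt .
\]

Each active edge also has a \emph{force} $F_e=\sum_\sigma\beta_\sigma U_\sigma$, with $F_{e^{-1}}=F_e^*$. The sum is over a bounded number of paths of length at most three having the same endpoints as $e$, and the coefficients are real and bounded. For a real parameter $\lambda$, we solve
\begin{equation}\label{sde}
dU_e=i\sqrt2\,dY_e\,U_e-U_e\,dt+\lambda(F_eU_e^*-U_eF_e^*)U_e\,dt,\qquad U_e(0)=B_e(0).
\end{equation}
The substitution $U_e=B_eV_e$ turns (\ref{sde}) into
\[
V_e'=\lambda B_e^*(F_eU_e^*-U_eF_e^*)B_eV_e .
\]
This is an ordinary differential equation in the Banach space of bounded families of operators. It is polynomial in $V$, $V^*$, and $\lambda$, with coefficients that are norm continuous in time. The factor multiplying $V_e$ is skew-adjoint, so $V_e$ stays unitary. The solution therefore exists for all time and is real analytic in $\lambda\in\mathbb R$.

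Put $v_t(\gamma)=\tau(U_\gamma(t))$. Suppose that $r\geq1$ of the positions in $\gamma$ are active, and let $\gamma^1,\dots,\gamma^r$ be the cyclic shifts of $\gamma$ starting at those positions. The free It\^o rule $dY_e\,A\,dY_f=\delta_{ef}\tau(A)\,dt$ gives
\[
\frac d{dt}v_t(\gamma)=-r\,v_t(\gamma)+\sum_{i=1}^r(\cS v_t+\lambda\cD v_t)(\gamma^i),
\]
where $\cD$ is given by (\ref{deform}) with the paths and coefficients of the force. Indeed, two occurrences of an edge contribute $-2v_t(e\delta_1)v_t(e\delta_2)$ if their orientations agree and $2v_t(\delta_1)v_t(\delta_2)$ if not, and we assign half of this to each occurrence.

When $\lambda=0$ the active variables remain free Haar unitaries, free from $\cB$, so that $v_t$ is constant. This shows that $r\,v_0(\gamma)=\sum_i\cS v_0(\gamma^i)$. For general $\lambda$ we therefore have
\begin{equation}\label{duhamel}
v_t(\gamma)=\frac1r\sum_{i=1}^r\left[e^{-rt}\,\cS v_0(\gamma^i)+\int_0^tre^{-r(t-u)}(\cS v_u+\lambda\cD v_u)(\gamma^i)\,du\right].
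\end{equation}
Note that the weights in time have total mass one. The corresponding stationary equation, at $\lambda=1$, is
\begin{equation}\label{stationary}
v(\gamma)=\frac1r\sum_{i=1}^r(\cS v+\cD v)(\gamma^i).
\end{equation}

\subsection{Proof of positivity}\label{pos.sec}

We have no analog of Proposition \ref{degree.prop} at finite time. The following weaker bound, however, holds for each scheme separately.

\begin{lemma}\label{half.lem}
A scheme with consistent equations and $n$ deformations has at most $n/2$ free classes.
\end{lemma}

\begin{proof}
Suppose there are $k$ free classes, and solve the equations in $\Z^{d+k}$ by giving each free class its own new direction. Every word in the tree is then closed. This follows by induction from the leaves, because total displacement is preserved by deformations and is additive under splittings.

For a closed word with steps $y_1,\dots,y_\ell$, consider the oriented area $\frac12\sum_{a<b}y_a\wedge y_b$. It is invariant under cyclic shifts and additive under splittings. A deformation changes it by plus or minus the oriented area of $e\sigma^{-1}$, which lies in a single coordinate plane. The initial loop and the leaves have no area in any plane containing a new direction. In such a plane, therefore, the changes add up to zero.

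List the nodes so that ancestors come first. Each new direction $j$ first appears as the label of a deformation whose root has a direction $i$ that is either old or appeared earlier. That deformation changes the area in the plane $\{i,j\}$ by $\pm1$, so some other deformation also changes it. Different new directions give different planes, since $j$ is the later of $i$ and $j$. Hence $n\geq2k$.
\end{proof}

\begin{proof}[Proof of positivity in Theorem \ref{positive.thm}]
Let all the edges of $\Z^d$ be active, let $F_e$ be $\beta$ times the sum over the staples of $e$, and take $\lambda=1$. Then $v_t(\gamma)$ is real analytic in $\beta$. Let $v_{t,n}(\gamma)$ be its Taylor coefficients at $\beta=0$.

Take coefficients in (\ref{duhamel}), pass to absolute values and suprema over time, and iterate. This bounds $\sup_t|v_{t,n}(\gamma)|$ by a sum over the schemes with $n$ deformations, in which each scheme is counted with its averaging coefficients and its number of labelings. By Lemma \ref{half.lem}, the number of labelings is at most $(2d)^{n/2}$. Lemma \ref{count.lem}, with the weight $\beta\sqrt{2d}$, now gives
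\begin{equation}\label{uniform}
\sum_n\beta^n\sup_t|v_{t,n}(\gamma)|\leq4^{|\gamma|-1}.
\end{equation}
By analyticity, $v_t(\gamma)$ equals the sum of its Taylor series at the given $\beta$.

By (\ref{duhamel}) and induction on degree and length, each $v_{t,n}(\gamma)$ converges as $t\to\infty$, and the limits form a formal solution of (\ref{stationary}). That equation has only one formal solution, and (\ref{root}) shows that the strong-coupling series is one. So $v_{t,n}\to w_n$, and (\ref{uniform}) gives $v_t(\gamma)\to w_\beta(\gamma)$. Since each $v_t$ is positive, so is $w_\beta$.
\end{proof}

\subsection{Decoupling the two half-spaces}

We first put the three reflections (\ref{planes}) in a common form. For $x_1=0$ and $x_1=x_2$, let $\mathbb G=\Z^d$. For $x_1=\frac12$, let $\mathbb G$ be obtained by contracting the edges that cross the hyperplane. This graph is a copy of $\Z^d$ in which the edges in $x_1=0$ are doubled. Its loops lift to loops in the original lattice, so $w_\beta$ is defined on them and satisfies (\ref{root}). The plaquettes that crossed the hyperplane now have length two.

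In each case $\theta$ acts on $\mathbb G$. It fixes some edges and exchanges the others, which form a positive side and a negative side. A plaquette containing edges of both sides is called \emph{cut}. It has the form
\[
p=\alpha_p(\theta\alpha_p)^{-1},
\]
where $\alpha_p$ is a path on the positive side joining two fixed vertices. This path has length one for $x_1=\frac12$ and length two for $x_1=x_2$. For $x_1=0$ there are no cut plaquettes. No edge lies in more than one cut plaquette.

We know that $w_\beta$ is a positive definite class function on the fundamental group of $\mathbb G$. The GNS construction and a choice of spanning tree give unitaries $U_e$ with $\tau(U_\gamma)=w_\beta(\gamma)$ for all loops $\gamma$. For each cut plaquette $p$, let $C_p$ be a standard circular element. We take these to be free from one another and from the $U_e$, and we set
\begin{equation}\label{X}
s=\sqrt\beta,\qquad X_p=sU_{\alpha_p}+sU_{\theta\alpha_p}+C_p .
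\end{equation}
We regard $C_p$ and $X_p$ as the variables of new edges joining the endpoints of $\alpha_p$. We will use the free Wick rule: for $C=C_p$ or $C=C_p^*$,
\begin{equation}\label{wick}
\tau(Cy)=\sum_{y=y_1C^*y_2}\tau(y_1)\tau(y_2).
\end{equation}

Let $e$ be an edge that is not fixed. Its \emph{decoupled force} is $\beta\sum_\sigma U_\sigma$, with one change. In the staple coming from a cut plaquette $p$, we replace the half of $p$ not containing $e$ by $X_p$, and the coefficient $\beta$ by $s$. The decoupled force involves no edges of the opposite side. The next lemma is the large-$N$ form of the usual Gaussian decoupling of the two sides.

\begin{lemma}\label{decouple.lem}
\begin{enumerate}
\item Traces of loops in the variables $U$ and $C$ satisfy (\ref{root}) whenever the root is an edge of $\mathbb G$.
\item Traces of loops in the variables $U$ and $X$ satisfy (\ref{root}) with the decoupled force, whenever the root is an edge of $\mathbb G$ that is not fixed. Here each $X_p$ counts as a single edge.
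\end{enumerate}
\end{lemma}

\begin{proof}
The trace of a loop in $U$ and $C$ is a sum over the noncrossing pairings of the factors $C_p$ with the factors $C_p^*$. A pairing cuts the loop into regions, each bounded by a loop in $\mathbb G$, and contributes the product of their traces. Apply (\ref{root}) to the region containing the root. An occurrence of $e^{\pm1}$ lies in that region exactly when no pair separates it from the root. Such pairings are the same as independent pairings of the two pieces of the splitting. Summing over pairings gives the first claim.

For the second claim, substitute (\ref{X}) and apply the first. If the root $e$ is in no cut plaquette, we are done. Otherwise, the splitting sums have additional terms, coming from the occurrences of $e$ hidden inside $X=X_p$. Orient the half of $p$ containing $e$ so that its holonomy is $A_1U_eA_2$, and orient $X$ and $C=C_p$ accordingly. Write the loop as $U_ey$. By (\ref{wick}), the additional terms are
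\begin{align*}
s\sum_{y=y_1X^*y_2}\tau(y_1A_2^*)\,\tau(A_1^*y_2)&=s\,\tau(A_1^*CA_2^*\,y),\\
-s\sum_{y=y_1Xy_2}\tau(U_ey_1A_1)\,\tau(U_eA_2y_2)&=-s\,\tau\big(U_e(A_1^*CA_2^*)^*U_e\,y\big).
\end{align*}
Their effect is to add $sA_1^*CA_2^*$ to the force. We may also add $\beta U_e=\beta A_1^*(A_1U_eA_2)A_2^*$, which contributes nothing to $\cD$. Together with the original staple from $p$, these terms make up $sA_1^*XA_2^*$, as required.
\end{proof}

\subsection{Proof of reflection positivity}

Our plan is to freeze all the operators just constructed and to generate the two sides afresh, using noises that are free from each other. Reflection positivity will then be clear at each finite time, and Lemma \ref{decouple.lem} will identify the long-time limit.

Let $\cB$ be generated by all the $U_e$ and $C_p$. For each edge of $\mathbb G$ that is not fixed, introduce an active copy with variable $\tilde U_e$, choosing orientations compatibly with $\theta$. For fixed edges, put $\tilde U_e=U_e$. Solve (\ref{sde}) with the decoupled force, evaluated on the variables $\tilde U$ and the frozen operators $X_p$.

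\medskip\noindent\emph{Step 1: finite time.}
Let $\mathcal N_\pm$ be generated by $\cB$ together with the initial unitaries and Brownian motions of one side. The variables $\tilde U_e(t)$ of that side belong to $\mathcal N_\pm$. Let $E_\cB$ be the trace-preserving conditional expectation onto $\cB$. The algebras $\mathcal N_+$ and $\mathcal N_-$ are free with amalgamation over $\cB$, so that
\[
\tau(xy)=\tau\big(E_\cB(x)E_\cB(y)\big),\qquad x\in\mathcal N_+,\ y\in\mathcal N_- .
\]
There is a trace-preserving isomorphism $\mathcal N_+\to\mathcal N_-$ that fixes $\cB$ and carries the initial unitary and Brownian motion of $e$ to those of $\theta e$. The equations of the two sides are mirror images with the same frozen coefficients. The isomorphism therefore carries $\tilde U_e(t)$ to $\tilde U_{\theta e}(t)$. For paths $\alpha_i$ as in the definition of reflection positivity, we obtain
\begin{equation}\label{gram}
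\tau\big(\tilde U_{\alpha_i}\tilde U_{\theta\alpha_j}^*\big)=\tau\big(E_\cB(\tilde U_{\alpha_i})\,E_\cB(\tilde U_{\alpha_j})^*\big),
\end{equation}
which is a positive semidefinite matrix. It remains to show that, at $\lambda=1$, the trace of every loop in $\tilde U(t)$ converges to its value under $w_\beta$.

\medskip\noindent\emph{Step 2: a bound uniform in time.}
Substitute (\ref{X}) into the forces, and consider loops in the variables $\tilde U$, $U$, and $C$. We expand their traces as formal series in $\lambda$ and $s$ by the following rules. If the loop has an active edge, we use (\ref{duhamel}). If not, we take the first position as the root and use either (\ref{wick}) or the first part of Lemma \ref{decouple.lem}. The rule (\ref{wick}) consists of splittings of the first kind only.

Call the directions $3,\dots,d$ \emph{transverse}. At each root we group all the staples in transverse directions into one type, with a label $b$. Every other term of the force is a type of its own. The scheme then determines the coordinates $(x_1,x_2)$ of every vertex and the kind of variable on every edge. In particular, it determines which positions are active, so the averaging coefficients do not depend on the labels.

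A root has at most four staples that are not transverse. At most one of these comes from a cut plaquette, and (\ref{X}) turns it into two terms with coefficient $\beta$ and one with coefficient $s$. There are thus at most six types with coefficient $\beta$ and at most one with coefficient $s$. All of them have length at most three.

Consider a scheme that has at least one labeling and has $n$ deformations with coefficient $\beta$. The proof of Lemma \ref{half.lem} applies to it, with each edge represented by its displacement. Every staple still has the same displacement as its root and encloses area in at most one coordinate plane. A staple with coefficient $s$ encloses either no area or area only in the plane $\{1,2\}$, so it is never one of the deformations counted in that proof. Hence there are at most $n/2$ free classes, and at most $(2d)^{n/2}$ labelings.

We may now apply Lemma \ref{count.lem} with weights adding up to at most $6\beta\sqrt{2d}+s\leq10^{-3}$. If $v_{t,j,m}(\gamma)$ is the coefficient of $\lambda^js^m$, we obtain
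\begin{equation}\label{uniform2}
\sum_{j,m}s^m\sup_t|v_{t,j,m}(\gamma)|\leq4^{|\gamma|-1}.
\end{equation}

This formal series represents the actual trace. Indeed, by (\ref{duhamel}), each Taylor coefficient of $v_t(\gamma)$ in $\lambda$ is a polynomial in $s$ and in finitely many frozen traces. The frozen traces are polynomials in $s$ and in values of $w_\beta$, and so they equal the sums of their series. Thus $\sum_mv_{t,j,m}(\gamma)s^m$ is the $j$th Taylor coefficient. Since $v_t(\gamma)$ is real analytic in $\lambda$, (\ref{uniform2}) shows that it equals the sum of the double series at $\lambda=1$.

\medskip\noindent\emph{Step 3: the limit.}
Set $\lambda=1$ and consider only loops in $\tilde U$ and $X$, with each $X_p$ again counted as one edge. This class of loops is closed under splitting and deformation at active roots. Every term of the force carries a positive power of $s$. As in Section \ref{pos.sec}, therefore, each coefficient in $s$ converges as $t\to\infty$. The limits form the unique formal solution of (\ref{stationary}) that has the given values on loops with no active edge.

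By the second part of Lemma \ref{decouple.lem}, which holds for all small $s\geq 0$, we get such a solution by replacing every $\tilde U_e$ by $U_e$. So this is the limit. By (\ref{uniform2}) we may pass to the limit in the sum of the series, and we conclude that
\[
\lim_{t\to\infty}\tau(\tilde U_\gamma(t))=\tau(U_\gamma)=w_\beta(\gamma)
\]
for every loop $\gamma$ in $\mathbb G$. In view of (\ref{gram}), the proof of Theorem \ref{positive.thm} is complete. \qed

\section{Comparison with the gauge theory}\label{gauge.sec}

\subsection{A lower bound on the plaquette}

We now return to finite $N$ and to the torus, whose set of unoriented edges we denote by $E$. Put $b=(d-1)\beta$. For a probability measure $\nu$ that is invariant under the automorphisms of the torus, let
\[
u(\nu)=\int\mathrm{Re}\,\tr(U_p)\,d\nu,\qquad \cF(\nu)=b\,u(\nu)-\frac{H(\nu\,|\,dU)}{N^2|E|},
\]
where $H$ is relative entropy. There are $(d-1)|E|/2$ plaquettes, so
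\begin{equation}\label{entropy}
H(\nu\,|\,\mu)=N^2|E|\big(\cF(\mu)-\cF(\nu)\big),\qquad \cF(\nu)\leq b\,u(\nu)\leq b .
\end{equation}

We use the trial measure of mean-field theory \cite{DZ}. The Gross--Witten formula \cite{GW}, proved in \cite{Joh}, states that for $a\geq1$,
\[
\lim_{N\to\infty}\frac1{N^2}\log\int_{U(N)}e^{aN^2\mathrm{Re}\,\tr(U)}\,dU=a-\tfrac12\log a-\tfrac34 .
\]
Let $\rho$ be the probability measure on $U(N)$ with density proportional to $e^{5N^2\mathrm{Re}\,\tr(U)}$. Its mean is a real multiple $m_NI$ of the identity. By convexity we may differentiate the formula at $a=5$, obtaining
\[
m_N\to0.9,\qquad N^{-2}H(\rho\,|\,dU)\to\tfrac14+\tfrac12\log5<1.055 .
\]
Under $\rho$, the empirical distribution of the eigenvalues converges in probability to a deterministic limit \cite{HP}.

\begin{proposition}\label{trial.prop}
Let $\nu_0$ be the law of independent edge variables, each with distribution $\rho$. There is an absolute constant $N_0$ such that, if $N\geq N_0$ and $b\geq2.99$, then $\cF(\nu_0)\geq0.3\,b$ and $u(\mu)\geq0.3$.
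\end{proposition}

\begin{proof}
The measure $\rho$ is invariant under inversion, so $\nu_0$ has the required invariance. We have $u(\nu_0)=m_N^4$, and
\[
0.9^4-\frac{1.055}{2.99}>0.303 .
\]
This gives the first bound. By (\ref{entropy}), $b\,u(\mu)\geq\cF(\mu)\geq\cF(\nu_0)$, which gives the second.
\end{proof}

\subsection{A second solution}

A limit of expectations need not solve the nonlinear equation (\ref{MM}) unless the Wilson loops concentrate. We get around this by running the Langevin dynamics from $\nu_0$ and letting $N$ tend to infinity before the time does.

\begin{proposition}\label{second.prop}
If $d\geq2$ and $(d-1)\beta\geq2.99$, then (\ref{MM}) has a symmetric positive solution with $w(p)\geq0.3$.
\end{proposition}

\begin{proof}
Give $\mathfrak u(N)$ the inner product $\langle X,Y\rangle=N^2\tr(X^*Y)$. Let $P_t$ be the semigroup generated by $\Delta+\nabla S\cdot\nabla$, which is reversible for $\mu$. Let $\nu_t$ be the law at time $t$ started from $\nu_0$, and let $h_t=d\nu_t/d\mu$. Each $\nu_t$ is invariant under automorphisms of the torus and under complex conjugation. By (\ref{entropy}), the usual formula for the dissipation of entropy, and symmetry among the edges,
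\begin{equation}\label{dissipation}
\frac d{dt}\cF(\nu_t)=\frac1{N^2}\int|\nabla^e\log h_t|^2\,d\nu_t
\end{equation}
for any edge $e$, where $\nabla^e$ is the gradient in $U_e$. In particular $\cF(\nu_t)$ increases, and $u(\nu_t)\geq0.3$ for all $t$ once $N\geq N_0$.

We next integrate by parts, as in the derivation of the finite-$N$ loop equation. (Compare \cite{DHK,Chatt}.) For $X$ in an orthonormal basis of $\mathfrak u(N)$, let $D_X$ be the derivative along $U_e\mapsto e^{\varepsilon X}U_e$. Let $R_\gamma(U)$ be the left-hand side of (\ref{MM}) minus the right-hand side, evaluated on the loop function $\gamma\mapsto\tr(U_\gamma)$ of the torus. The identities
\[
\sum_XXAX=-\tr(A)I,\qquad\sum_X\tr(XA)\,\tr(XB)=-N^{-2}\,\tr(AB)
\]
give
\[
\sum_X\big[D_X\tr(XU_\gamma)+\tr(XU_\gamma)D_XS\big]=-R_\gamma .
\]
Since $D_X(\tr(XU_\gamma)h_te^S)$ has Haar integral zero, it follows that
\[
\int R_\gamma\,d\nu_t=\int\sum_X\tr(XU_\gamma)\,D_X\log h_t\,d\nu_t .
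\]
Now $\sum_X|\tr(XU_\gamma)|^2=N^{-2}$. By the Cauchy--Schwarz inequality, $|\int R_\gamma\,d\nu_t|^2$ is at most the quantity in (\ref{dissipation}). Since $0\leq\cF(\nu_t)\leq b$, every interval $[0,T]$ contains a time $t$ such that
\begin{equation}\label{defect}
\left|\int R_\gamma\,d\nu_t\right|^2\leq\frac bT\qquad\text{for all $e$ and $\gamma$.}
\end{equation}

We claim that for fixed $L$, $T$, and $\gamma$, the variance of $\tr(U_\gamma)$ under $\nu_t$ tends to zero as $N\to\infty$, uniformly for $t\leq T$. Let $f$ be its real or imaginary part, so that $|\nabla f|\leq|\gamma|/N$. The Ricci curvature is nonnegative, and the Hessian of $S$ is bounded independently of $N$. The Bakry--\'Emery gradient bound and local Poincar\'e inequality \cite{BGL} therefore give, for $t\leq T$,
\[
|\nabla P_tf|\leq K/N,\qquad P_t(f^2)-(P_tf)^2\leq K/N^2,
\]
with $K$ independent of $N$.

It remains to bound the variance of $P_tf$ under $\nu_0$. Under that measure we may write $U_e=V_e\Lambda_eV_e^*$, where the $V_e$ are independent Haar unitaries, independent of the diagonal matrices $\Lambda_e$. Because the empirical eigenvalue distribution converges, we may order the eigenvalues so that $\Lambda_e$ is at distance $o(N)$, in mean square, from a deterministic matrix. Replacing each $\Lambda_e$ by that matrix changes $P_tf$ by $o(1)$ in mean square. The result is a $(2K/N)$-Lipschitz function of the $V_e$. Its variance is $O(N^{-2})$, since the Laplacian on $U(N)$ has spectral gap $1$ in our metric. This proves the claim.

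Finally, for each integer $j\geq3$ take $L=T=j$. Choose $N\geq N_0$ so large that these variances are at most $1/j$ for all loops of length at most $j$, and then choose $t$ as in (\ref{defect}). Projecting loops from $\Z^d$ to the torus, we obtain symmetric positive loop functions $w^{(j)}(\gamma)=\int\tr(U_\gamma)\,d\nu_t$. They are bounded by $1$ and have $w^{(j)}(p)\geq0.3$. Let $w$ be a pointwise limit of a subsequence. For fixed $e$ and $\gamma$ and large $j$, the sums in (\ref{MM}) have the same terms on the torus as on $\Z^d$. The expectations of the products factor in the limit, so (\ref{defect}) shows that $w$ solves (\ref{MM}).
\end{proof}

\subsection{Proof of the main theorem}

Let $d$ and $\beta$ be as in Theorem \ref{main.thm}. Then $\beta\leq\beta_d$, and
\[
6\beta\sqrt{2d}+\sqrt\beta\leq6\sqrt2\cdot10^{-4}+10^{-2}d^{-1/4}<10^{-3}.
\]
By Theorems \ref{radius.thm} and \ref{positive.thm}, the series converges to a symmetric, positive, reflection positive solution. By (\ref{arealaw}),
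\[
|w_\beta(p)|\leq64\,\beta/\beta_d\leq6.4\cdot2^{1/4}d^{-1/4}<0.05 .
\]
This is Point 1. Since $(d-1)\beta\geq2.99$, Points 2 and 3 follow from Propositions \ref{trial.prop} and \ref{second.prop}. \qed

\end{document}
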